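\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bt}{\bar\tau}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}

\begin{document}
\title{Nonuniform Codes for Asymmetric Errors:\\ A Polynomial Gap Below the Linear Programming Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a nonuniform code, the number of asymmetric errors that a codeword corrects depends on its weight. Zhou, Jiang and Bruck bounded the asymptotic rate of these codes by the capacity of the Z-channel and suggested that the capacity might be attained. All stronger bounds known to us come from Delsarte's linear program. Let $U(p)$ be the best rate bound that this program can give at crossover probability $p$. We prove that the rate is at most $U(p)-(p(1-p))^{\Lambda}$ for every $0<p<1$, where $\Lambda$ is an absolute constant. This follows from a gap of the same kind for constant-weight codes, valid at every relative weight and every nontrivial relative distance. The proof shows that a code near the linear programming bound needs an oscillating distance distribution, and excludes the oscillation by a bilinear exponential sum estimate. We also treat binary asymmetric channels.
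\end{abstract}

\section{Introduction}

In many memories a stored $1$ can decay to $0$ while a stored $0$ is stable. The model is the Z-channel, in which each $1$ is lost independently with probability $p$. A heavy codeword then suffers more errors than a light one. For this reason Zhou, Jiang and Bruck \cite{ZJB} introduced \emph{nonuniform codes}, in which a codeword of weight $w$ has to correct
$$t_\downarrow(w)=\min\Big\{s:\sum_{i=0}^s\binom wi p^i(1-p)^{w-i}\ge 1-q_e\Big\}$$
errors of type $1\to0$. Here $0<q_e<1$ is the tolerated failure probability. Let $B_\beta(n,p,q_e)$ be the largest size of such a code of length $n$, and let $\eta_\beta=\limsup_n\frac1n\ln B_\beta(n,p,q_e)$. Rates and the entropy function $H$ are in nats. The asymptotic result of \cite{ZJB} is
\begin{equation}\label{old}
\max_{0\le\theta\le1-p}\Big[H(\theta)-\theta H(p)-(1-\theta)H\big(\tfrac{p\theta}{1-\theta}\big)\Big]\le\eta_\beta\le\max_{0\le\theta\le1}\big[H((1-p)\theta)-\theta H(p)\big].
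\end{equation}
The right side is a sphere-packing bound. It equals the channel capacity, and \cite{ZJB} raised the possibility that it is attained.

The codewords of one weight form a constant-weight code, so Delsarte's linear program \cite{Del} applies to them. It contains the sphere-packing bound, and the solution of McEliece, Rodemich, Rumsey and Welch \cite{MRRW} is stronger. Their bounds were improved in 2026 by OpenAI \cite{OAI}, Alrabiah and Guruswami \cite{AG}, and Gay, Jeronimo and Liu \cite{GJL}; see \cite{ABCR} for the constant-weight case. These improvements are again solutions of Delsarte's program \cite{Barg,Sal1}. For unrestricted binary codes, Salmon \cite{Sal1,Sal2} determined the exact exponent of the program through an obstacle problem for subharmonic functions.

Let $U(p)$ be the bound on $\eta_\beta$ obtained by solving Delsarte's program optimally at every weight. Our main result, Theorem~\ref{main}, is that
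$$\eta_\beta\le U(p)-\big(p(1-p)\big)^{\Lambda}\qquad\text{for all }0<p,q_e<1,$$
with an absolute constant $\Lambda$. Thus the upper bound in (\ref{old}) is improved beyond every solution of the program, for all $p$. The gain decays at most polynomially at the two ends of the range. We do not compute $\Lambda$, and the gain below $U(p)$ that the proof gives is numerically very small.

\begin{Example}
For $p=0.1$, the two sides of (\ref{old}) are about $0.574$ and $0.763$ bits. Formula (\ref{explicit}) below gives $U(0.1)\approx0.715$ bits.
\end{Example}

We use the following notation.
$$\begin{array}{ll}
J(n,w)&\text{the binary words of length $n$ and weight $w$}\\
d(\x,\y)&\text{half the Hamming distance between two words of $J(n,w)$}\\
v_j&\binom wj\binom{n-w}j,\text{ the number of words at distance $j$ from a given one}\\
\theta,\ \tau&\text{the limits of $w/n$ and $t/n$, where $t$ is the required minimum of $d$}\\
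\bt&\theta(1-\theta),\text{ the typical value of }d/n
\end{array}$$

Section~\ref{basic} collects basic properties of constant-weight codes. Sections~\ref{extremal} and~\ref{lp} describe near-optimal solutions of the program in the detail that we need, using a constant-weight analogue of Salmon's obstacle problem. Section~\ref{cancel} proves the exponential sum estimate, and Section~\ref{upper} uses it to pass below the program. Section~\ref{perf} returns to nonuniform codes, and Section~\ref{concl} concludes.

\section{Basic Properties}\label{basic}

Let $A(n,2t,w)$ be the largest size of a code $\mathcal C\subseteq J(n,w)$ with $d\ge t$ between distinct codewords. Let $R(\theta,\tau)$ be the largest limit point of $\frac1n\ln A(n,2t,w)$ as $w/n\to\theta$ and $t/n\to\tau$. By complementation we may assume $w\le n/2$.

For independent uniform codewords $X,Y$, define $V$, $W$ and $a_j$ by
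$$V(z)=\binom nw^{-1}\sum_jv_jz^j,\qquad W(z)=\E z^{d(X,Y)}=\binom nw^{-1}\sum_ja_jv_jz^j.$$
Then $a_0=\binom nw/|\mathcal C|$, and $a_j=0$ for $0<j<t$. Call a real polynomial $P=\sum_{j\le w}P_jz^j$ \emph{positive} if the matrix $M_P=(P_{d(\x,\y)}/v_{d(\x,\y)})$ on $J(n,w)$ is positive semidefinite. The row sums of $M_P$ are $P(1)$, so summing its entries over $\mathcal C^2$ gives Delsarte's inequality
\begin{equation}\label{del}
P(1)\le\sum_ja_jP_j.
\end{equation}
The linear programming bound is the infimum of $\binom nwP(0)/P(1)$ over positive $P$ with $P(1)>0$ and $P_j\le0$ for $j\ge t$. Its exponent $R_{LP}(\theta,\tau)$ is defined in the same way as $R(\theta,\tau)$.

For a complex $2\times2$ matrix $g$, put $z(g)=g_{01}g_{10}/(g_{00}g_{11})$ and $F_P(g)=g_{00}^{n-w}g_{11}^wP(z(g))$.

\begin{Lemma}\label{kernel}
$P$ is positive if and only if $F_P(b^*b')$ is a positive semidefinite kernel in the $2\times2$ matrices $b,b'$. A product of positive polynomials is positive, the lengths and weights being added. A positive $P$ satisfies $|P(-a)|\le P(0)(1+a)^{n/2}$ for $a\ge0$.
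\end{Lemma}
\begin{proof}
Extend $M_P$ by zero to $\{0,1\}^n$. Then $F_P(g)=\binom nw^{-1}\operatorname{Tr}(M_Pg^{\otimes n})$. So the kernel is positive semidefinite exactly when $\operatorname{Tr}(M_PT^*T)\ge0$ for all $T$ in the span of the $b^{\otimes n}$. This span consists of all matrices commuting with coordinate permutations, and it contains the spectral projections of $M_P$. This proves the first claim. The second is Schur's product theorem. For unitary $g$ we have $|F_P(g)|\le F_P(I)=P(0)$, and a rotation with $z(g)=-a$ gives the third.
\end{proof}

The next lemma is the averaging argument of Bassalygo, Elias and Rodemich; compare \cite{Sam}.

\begin{Lemma}\label{transfer}
If $0<\theta'\le\theta\le\frac12$, then $R(\theta,\tau)-H(\theta)\le R(\theta',\tau)-H(\theta')$. The same holds for $R_{LP}$.
\end{Lemma}
\begin{proof}
Assume $\theta'<\theta$. Let $w'\sim\theta'n$, and solve $\lambda(1-\theta')+(1-\lambda)\theta'=\theta$. Take $\mathbf s$ uniform among the words of a fixed weight $\sim\lambda n$ that has the parity of $w-w'$. Each word of $J(n,w)$ lies in $S=\{\x\in J(n,w):\x+\mathbf s\in J(n,w')\}$ with the same probability $q=e^{o(n)}\binom n{w'}/\binom nw$. Averaging $|\mathcal C\cap S|$ proves the first claim.

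For the second, scale a feasible matrix $M'$ on $J(n,w')$ to have mean $1$, so that $M'\succeq\mathbf1\mathbf1^T$. The matrix
$$q^{-2}\,\E\big[M'(\x+\mathbf s,\y+\mathbf s)1_S(\x)1_S(\y)\big]$$
is permutation invariant, dominates $\mathbf1\mathbf1^T$, and has the required signs. Its diagonal is that of $M'$ divided by $q$.
\end{proof}

Johnson's bound gives $R(\theta,\tau)=0$ for $\tau>\bt$. For $0<\tau\le\bt$ we have
\begin{equation}\label{crude}
2(\bt-\tau)^2\le R(\theta,\tau)\le H(\sqrt{\bt-\tau}).
\end{equation}
The left side follows from Gilbert's bound and Hoeffding's inequality. The right side follows from Lemma~\ref{transfer} with $\theta'(1-\theta')\uparrow\tau$, and the subadditivity of $H$.

\section{An Extremal Problem}\label{extremal}

For $0<\theta\le\frac12$ and $\rho>0$, let $\mathcal F(\theta,\rho)$ consist of the subharmonic functions $f$ on $\mathbb C$ with
\begin{equation}\label{obst}
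f(z)\le\theta\ln^+|z|,\qquad m_f(a):=f(-a)-\tfrac12\ln(1+a)\le-\rho\quad(a\ge0).
\end{equation}
We use the standard properties of such extremal problems \cite{ST}. The class has a largest member $u=u_{\theta,\rho}$. The function $u-\theta\ln^+|z|$ is continuous on the Riemann sphere and takes values in $[-\rho,0]$. The Riesz measure $\mu$ of $u$ has mass $\theta$. It is carried by the points of the unit circle where $u=0$ and the points $-a$ where $m_u(a)=-\rho$.

For $0<\tau<\bt$, let $\varrho(\theta,\tau)$ be the largest $\rho$ such that
\begin{equation}\label{slope}
u_{\theta,\rho}(r)\ge\tau\ln r\qquad(0<r\le1).
\end{equation}
It exists because $u_{\theta,\rho}$ is nonincreasing and $1$-Lipschitz in $\rho$ and tends to $-\infty$. The competitor $\tau\ln|z|$ gives $\varrho\ge\frac12H(2\tau)\ge\tau$. In this section $c,C$ are absolute positive constants.

\subsection{Shape of the Solution}

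\begin{Lemma}\label{shape}
Suppose that $u(1)=0$.
\begin{enumerate}
\item $u(re^{i\omega})$ is even in $\omega$ and nonincreasing on $[0,\pi]$. Hence $u(e^s)$ is convex, and the zeros of $u$ on the circle form an arc $|\omega|\le\alpha$. On $[0,\alpha)$, the inner and outer radial derivatives at $e^{i\omega}$ satisfy $0\le y_-(\omega)\le y_+(\omega)\le\theta$. The function $y_-$ is nondecreasing and $y_+$ is nonincreasing.
\item If $\alpha<\pi$, then $m_u=-\rho$ on an interval $[0,a_0]$ with $0<a_0\le\infty$, and $m_u$ decreases beyond it. If $\alpha=\pi$, the same holds for $m_u$ restricted to $[0,1]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $z\mapsto z^*$ be reflection in a nonreal line through $0$. On the side containing the positive axis, replace $u(z)$ by $\max\{u(z),u(z^*)\}$. The result is subharmonic and satisfies (\ref{obst}), so it equals $u$. This proves the angular monotonicity. The derivatives $y_\pm$ exist by reflection in the arc. Their properties follow from this monotonicity, subharmonicity and (\ref{obst}).

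At a point $-e^s$ where $u$ is harmonic, $u_{ss}=-u_{\omega\omega}\le0$. So $m_u(e^s)$ is strictly concave on each component of $\{m_u<-\rho\}$ in the stated range. It is bounded as $s\to-\infty$. Therefore no component can have a right endpoint at which $m_u=-\rho$. Finally, if $a_0=0$, the minimum principle would give $u(0)\ge0$.
\end{proof}

We call $[-a_0,0]$ the \emph{slit}. Put $y(z)=\int\frac z{z-\zeta}\,d\mu(\zeta)$, so that $\re y=\partial u/\partial\ln|z|$. Its boundary values on the arc are $y_\pm$, and $\re y(-a)=\frac a{2(1+a)}$ on the slit. In the rest of this subsection, if $\alpha=\pi$ we assume $a_0<1$ and work only in the disc.

Near an endpoint $e\ne0,\infty$ of the slit or the arc, $u$ minus the corresponding obstacle, $\frac12\ln|1-z|-\rho$ or $0$, is the real part of a power series in $\sqrt{z-e}$. Subharmonicity and (\ref{obst}) force opposite signs on the coefficient of $\sqrt{z-e}$. So this coefficient vanishes, and $y$ has a finite limit at $e$. The expansion at $0$ gives $y=O(|z|^{1/2})$. At infinity, $y=\theta+O(|z|^{-1})$ if $a_0<\infty$. Otherwise $\theta=\frac12$ and $y=\frac12+O(|z|^{-1/2})$. It follows that
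$$\Gamma(z)=(z-1)\big[(\theta-y)(1-\theta-y)-y^2/z\big]$$
is bounded. On both sides of the slit,
$$\Gamma(-a)=\tfrac{(1+a)^2}a(\im y)^2+a(\tfrac14-\bt)-\bt.$$
So $\Gamma$ is holomorphic across the slit. Its values on the arc give $|\Gamma|\le C$. The last display then bounds $y$ on the slit, and hence $|y|\le C$ everywhere.

We will use the following fact twice. Let $\Phi$ be holomorphic off $(-\infty,0]$, with $|\Phi|\le C$ and with $|\im\Phi|\le C|z+1|$ on that ray. Then
\begin{equation}\label{holder}
|\Phi(e^{i\omega})-\Phi(e^{i\omega'})|\le C|\omega-\omega'|^{1/2}\qquad(0\le\omega,\omega'<\pi).
\end{equation}
Indeed, the Poisson integral gives $|\im\Phi|\le C|z+1|^{1/2}$, and so $|\Phi'|\le C|z+1|^{-1/2}$ on the circle. Note that $\im(y-\frac14)^2=O(|z+1|)$ on the ray.

\subsection{The Case of a Full Circle}

Let $K(k),E(k)$ be the complete elliptic integrals and $k'=\sqrt{1-k^2}$. For $0<k\le1$, put
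$$\tau_k=\frac14-\frac{E(k)}{2\pi},\qquad\theta_k=\frac14-\frac{k'K(k)}{2\pi},\qquad\rho_k=\frac1\pi\int_0^kK(\sqrt{1-x^2})\big(K(x)-E(x)\big)\frac{dx}x,$$
with $\theta_1=\frac14$. The inequality $E>k'K$ and the power series of $K,E$ give
\begin{equation}\label{ell}
\theta_k\le k^2/4\le4\tau_k,\qquad\theta_k-\tau_k\ge ck^4.
\end{equation}

\begin{Lemma}\label{flat}
The function $u_{\theta,\rho}$ vanishes on the whole circle exactly when $\rho=\rho_k$ and $\theta\ge\theta_k$ for some $k$. In that case $y_-(0)=\tau_k$, $\varrho(\theta,\tau_k)=\rho_k$, and $y_-(\omega)\ge\theta_k-C(\pi-\omega)^{1/4}$. If also $\theta\le\frac14$, then $u=\theta\ln|z|$ for $|z|\ge1$, and $m_u$ is nonincreasing on $[0,\infty)$.
\end{Lemma}
\begin{proof}
If $\alpha=\pi$, then $\rho\le\frac12\ln2$. In the disc, $u$ is then the largest nonpositive subharmonic function $u_\rho$ with $m_{u_\rho}\le-\rho$, because the maximum of $u$ and a competitor can be glued to $u$ along the circle. Every $\rho\le\frac12\ln2$ occurs, since $\frac14\ln|z|\in\mathcal F(\frac14,\rho)$. This also shows $y_-\le\frac14$.

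Let $\rho<\frac12\ln2$, so that $a_0<1$. The map $s=-4z/(1-z)^2$ takes the disc to $\mathbb C\setminus[1,\infty)$ and the slit to an interval $[0,k^2]$. Since $y$ is real on the circle, it is a bounded holomorphic function of $s$ off $[0,k^2]$. On that interval, $1-4\re y=\sqrt{1-s}$. Poisson's formula gives
$$1-4y=\frac2\pi\int_0^{\pi/2}\frac{\sqrt{s(s-k^2)}}{s-k^2\sin^2\phi}\sqrt{1-k^2\sin^2\phi}\;d\phi\qquad(s\ge1).$$
Taking $s=\infty$ and $s=1$, we get $y_-(0)=\tau_k$ and $y_-(\pi)=\theta_k$. Applying (\ref{holder}) to $(y-\frac14)^2$, reflected in the circle, gives the lower bound on $y_-$.

Let $h_k$ be the harmonic measure of the slit in the disc. Up to sign it is the real part of a primitive of $[2K(k')\sqrt{s(s-k^2)(1-s)}]^{-1}$. Its inward derivative at $z=1$ is therefore $1/(2K(k'))$. If $\rho<\tilde\rho$ have parameters $k,\tilde k$, the maximum principle gives
$$(\tilde\rho-\rho)h_k\le u_\rho-u_{\tilde\rho}\le(\tilde\rho-\rho)h_{\tilde k}.$$
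So $k$ is continuous and increasing in $\rho$, and $d\rho=2K(k')\,d\tau_k$. Since $\tau_k\to0$ as $\rho\to0$, we get $\rho=\rho_k$. As $\rho\uparrow\frac12\ln2$, the strict concavity in Lemma~\ref{shape} forces $a_0\to1$. The case $k=1$ follows in the limit.

The condition $\theta\ge\theta_k$ is necessary because $y_-\le\theta$. For $\theta_k\le\theta\le\frac14$, gluing $u_\rho$ to $\theta\ln|z|$ gives a subharmonic function with nonincreasing $m$, and this is $u_{\theta,\rho}$. Increasing $\theta$ keeps $\alpha=\pi$. Finally, the lower bound $(\tilde\rho-\rho)h_k$ holds for $u_{\theta,\rho}-u_{\theta,\tilde\rho}$ for every $\tilde\rho>\rho$. Hence (\ref{slope}) with $\tau=\tau_k$ fails beyond $\rho_k$.
\end{proof}

\subsection{Reduction of the Weight}

Call $u_{\theta,\rho}$ \emph{reduced} if $u(1)=0$, $\alpha>0$, $m_u$ is nonincreasing, $|y|\le C$, and
\begin{equation}\label{red}
y_+(\omega)\ge\bt,\qquad y_-(\omega)\ge\bt-C(\alpha-\omega)^{1/4}\qquad(0\le\omega<\alpha).
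\end{equation}

\begin{Lemma}\label{reduce}
Let $0<\tau<\bt$, $\kappa=\min\{\tau,\bt-\tau\}$ and $\rho=\varrho(\theta,\tau)$. There is $\theta'\le\theta$ such that $u_{\theta',\rho}$ is reduced and its slope $\tau'=y_-(0)$ satisfies $\tau'\le\tau$ and $\min\{\tau',\theta'(1-\theta')-\tau'\}\ge\kappa^C$.
\end{Lemma}
\begin{proof}
Let $u=u_{\theta,\rho}$. Its inner slope $\tau'$ at $1$ is at most $\tau$, by (\ref{slope}). Since $u\le-\tau/2$ on $[-\tau,0]$, we have $u(\frac12)\le-c\tau^2$. Convexity then gives $\tau'\ge c\tau^2$.

If $\alpha=\pi$, choose $\theta'\le\frac12$ with $\theta'(1-\theta')=\min\{\theta_k,\bt,\frac3{16}\}$. Then $\theta_k\le\theta'\le\min\{\theta,\frac14\}$. The claims follow from Lemma~\ref{flat}, (\ref{ell}) and $\tau_k<\frac1{10}$.

If $\alpha=0$, then $\Gamma$ is bounded and entire, so $\Gamma=\Gamma(1)=0$. This gives $y(1)=\bt>\tau$, which is impossible.

Let $0<\alpha<\pi$. We prove (\ref{red}) with $\theta'=\theta$. Let $\mu_1$ be the part of $\mu$ on the slit, written in the variable $a$. Then
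$$S(\omega):=\frac{y_-+y_+}2=\frac\theta2+\frac12\int\frac{1-a^2}{|e^{i\omega}+a|^2}\,d\mu_1(a).$$
The function $h(z)=u(z)-u(1/\bar z)-\frac12\ln|z|$ vanishes on the circle. It equals $m_u(a)-m_u(1/a)\ge0$ at $-a\in(-1,0)$, and it is harmonic elsewhere in the disc. So $h\ge0$, and its radial derivative gives $S\le\frac14$.

If $a_0>1$, then $h$ vanishes on $(-1,-1/a_0)$ and hence is subharmonic there. Thus in all cases $\mu_1|_{(0,1)}$ dominates the image of $\mu_1|_{(1,\infty)}$ under $a\mapsto1/a$. The integrand above is odd under this map, and it increases with $\omega$ for $a<1$. So $S$ is nondecreasing.

Next consider $(\Gamma(z)-\Gamma(1/z))/(z-1/z)$. It is a bounded holomorphic function of $z+1/z$ off $[2\cos\alpha,2]$, and it vanishes at infinity. On the arc, $\im\Gamma=(\bt-y_\pm)\sin\omega$, so the real part of this function on the interval is $\bt-S$. The minimum principle gives $S(\alpha)\ge\bt$. Since $y_\pm(\alpha)=S(\alpha)$, we get $y_+\ge\bt$.

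Finally, $\Phi=(y(z)-\frac14)^2+(y(1/z)-\frac14)^2$ is holomorphic across the arc, where it equals $2(\frac14-S)^2+\frac12(y_+-y_-)^2$. Using $S(\omega)\le S(\alpha)\le\frac14$ and (\ref{holder}), we find
$$2\big(S(\alpha)-S(\omega)\big)^2+\tfrac12\big(y_+(\omega)-y_-(\omega)\big)^2\le\Phi(e^{i\omega})-\Phi(e^{i\alpha})\le C(\alpha-\omega)^{1/2}.$$
This gives the bound on $y_-$.
\end{proof}

\section{The Linear Programming Bound}\label{lp}

We now turn subharmonic functions into positive polynomials. For positivity of coefficients, this idea appears in Bergweiler and Eremenko \cite{BE}. Our tool is the positivity theorem of Catlin and D'Angelo \cite{CD}.

\subsection{A Positivity Criterion}

For a subharmonic $f$ of mass $\theta$, put
$$\hat f(g)=f(z(g))+(1-\theta)\ln|g_{00}|+\theta\ln|g_{11}|,\qquad D_f(b,b')=\hat f(b^*b)+\hat f(b'^*b')-2\hat f(b^*b').$$
$D_f$ depends only on the directions of the columns, so we regard $b,b'$ as points of $\mathbb P^1\times\mathbb P^1$. Note that $z(b^*b)\in[0,1]$. Call $f$ \emph{strict} if it is harmonic near $[0,1]$ and $D_f\ge c\operatorname{dist}^2$ for some $c>0$.

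\begin{Lemma}\label{cs}
Let $f$ be subharmonic, with $f(\bar z)=f(z)$ and with $f-\theta\ln^+|z|$ continuous on the sphere. Suppose that, for some $0<\eta<1$, its Riesz measure lies in $[-1,-\eta]\cup\{|z|\ge1\}$ and $m_f$ is nonincreasing on $[\eta,\infty)$. Then for $0<r,\epsilon,\tau<1$, the following function is strict:
$$f^{r,\epsilon}(z)=(1-\epsilon)f(rz)+\epsilon\theta\ln|1+\tau rz|.$$
\end{Lemma}
\begin{proof}
For $g=b^*b'$, the expression $g_{00}g_{11}+\tau rg_{01}g_{10}$ is a positive definite Hermitian form in the tensor products of the columns. So the second term contributes at least $c\operatorname{dist}^2$. We rename $f(rz)$ as $f$, which preserves the hypotheses with the slit rescaled, and show $D_f\ge0$. By continuity we may take all matrices generic.

Put $\chi=1/(1-z)$ and $\tilde f(\chi)=f(z)+\frac12\ln|\chi|$. Up to a constant, $\tilde f$ is the logarithmic potential of a compactly supported measure on $[0,1)\cup\{\re\chi\le\frac12\}$, with an atom $\frac12-\theta$ at $0$. It is nondecreasing on $[0,\infty)$. Up to $1/(1+\eta/r)$ this is the hypothesis on $m_f$, and beyond that point all the mass lies to the left. Moreover,
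\begin{equation}\label{split}
\hat f(g)=\tilde f\Big(\frac{g_{00}g_{11}}{\det g}\Big)+\frac12\ln|\det g|+\Big(\frac12-\theta\Big)\ln\Big|\frac{g_{00}}{g_{11}}\Big|.
\end{equation}

Let $g(\zeta)=b^*\operatorname{diag}(1,\zeta)b$. We claim that $\hat f(g(\zeta))\le\hat f(g(|\zeta|))$. Put $e_1=b_{00}b_{11}$ and $e_2=b_{01}b_{10}$. After a positive rescaling of $\zeta$, the quotient $g_{00}/g_{11}$ is proportional to $(1+\lambda\zeta)/(\lambda+\zeta)$ with $\lambda>0$, and
$$\chi=c_0+c_1(\zeta+1/\zeta),\qquad c_0=\frac{|e_1|^2+|e_2|^2}{|e_1-e_2|^2}\ge\frac12,\qquad c_1=\frac{|e_1e_2|}{|e_1-e_2|^2}.$$
The unit circle maps onto an interval in $(0,\infty)$ that contains $1$. Replacing $\zeta$ by $1/\zeta$ changes only radial terms and the sign of the last term of (\ref{split}). So it is enough to treat $|\zeta|<1$, with either sign.

Apply the Riesz decomposition in the disc. Up to a radial term, (\ref{split}) is the Poisson integral of $\tilde f(c_0+2c_1\cos\phi)$ plus a positive, conjugation-symmetric mixture of the functions
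$$B_\beta(\zeta)=\ln\Big|\frac{\zeta-\beta}{1-\bar\beta\zeta}\Big|,\qquad\re\beta\le0.$$
Here the last term of (\ref{split}) either doubles or cancels the atom. On each circle $|\zeta|=\text{const}$, the Poisson integral is largest on the positive axis, because its boundary values decrease with $|\phi|$. On the same circle, $B_\beta$ is an increasing concave function of $|\zeta-\beta|^2$. The mean of $|\zeta-\beta|^2$ and $|\zeta-\bar\beta|^2$ is at most $\big||\zeta|-\beta\big|^2$. So $B_\beta+B_{\bar\beta}$ is also largest on the positive axis. This proves the claim.

The claim has two consequences. Diagonalizing a unitary $o$ gives $\hat f(b^*ob)\le\hat f(b^*b)$. By the three circles theorem, $\hat f$ is convex along the geodesics $b^*\operatorname{diag}(e^{\lambda_0s},e^{\lambda_1s})b$ of the cone of positive definite matrices.

Given $b,b'$, rescale the columns of $b'$ so that $g=b^*b'$ is symmetric. The map $h\mapsto g\bar h^{-1}g^*$ is an isometric involution of the cone. It exchanges $b^*b$ and $\overline{b'^*b'}$, so it fixes their midpoint $h_0$. Write $\bar h_0=eh_0e^*$ with $e$ diagonal and unitary. Then $o=h_0^{-1/2}ge\,h_0^{-1/2}$ is unitary, and
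$$2\hat f(g)=2\hat f(h_0^{1/2}oh_0^{1/2})\le2\hat f(h_0)\le\hat f(b^*b)+\hat f(b'^*b').\qedhere$$
\end{proof}

Say that real polynomials $P$ of degree at most $w$, one for each $n$, \emph{approximate} $f$ if they take positive values on $[0,1]$, if $\frac1n\ln|P|\to f$ uniformly in a complex neighborhood of $[0,1]$, and if, uniformly on $\mathbb C$,
$$|P(z)|^{1/n}\max(1,|z|)^{-w/n}\le e^{f(z)}\max(1,|z|)^{-\theta}+o(1).$$
We obtain such polynomials by placing $w$ zeros symmetrically on the support of the Riesz measure, so that the counting measures divided by $n$ converge to it, and normalizing at $z=1$. We call these \emph{discretizations} of $f$.

\begin{Lemma}\label{pos}
For large $n$, the following hold.
\begin{enumerate}
\item Polynomials that approximate a strict function are positive.
\item Let $f$ have a Riesz measure compactly supported off $[0,\infty)$, with $f(z)=f(\bar z)\le f(|z|)$. Then a discretization $Q$ of $f^{r,\epsilon}$ satisfies $Q_j\ge\frac cn\inf_{x>0}Q(x)x^{-j}$ for $0\le j\le w$, with $c>0$ independent of $n$.
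\end{enumerate}
\end{Lemma}
\begin{proof}
We repeat the argument of \cite{CD}, since our polynomials are not powers of a fixed one. In case 1, let $F(b,b')=F_P(b^*b')$ on $\mathbb P^1\times\mathbb P^1$. In case 2, let $F(b,b')=Q(\bar bb')$ on $\mathbb P^1$. Let $l$ be the complex dimension, and put
$$D=-\frac1n\ln\frac{|F(b,b')|^2}{F(b,b)F(b',b')}.$$
The functions $D$ converge smoothly in a fixed neighborhood of the diagonal, and $D\ge c\operatorname{dist}^2$ everywhere. In case 2 this follows from $f(z)\le f(|z|)$, the convexity of $f(e^s)$, and the added logarithm.

In local coordinates, $D(b,b')=q_{b'}(b-b')+O(|b-b'|^3)$ for a positive Hermitian form $q_{b'}$. Let $d\nu=(n/\pi)^l\det q_b\,d\mathrm{Leb}$. Give the homogeneous polynomials $s$ of the relevant degree the norm $\|s\|^2=\int|s|^2F(b,b)^{-1}d\nu$. The coefficient matrix of $F$ in an orthonormal basis is the matrix of
$$Ts(b')=\int s(b)\frac{F(b,b')}{F(b,b)}\,d\nu(b).$$
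Near $b'$, the integrand is $e^{-nD}$ times the holomorphic function $s(b)F(b',b')/F(b',b)$. Replace $e^{-nD}d\nu$ by the normalized Gaussian $e^{-nq_{b'}}$ on a small fixed ball. By the mean value property, the integral becomes $s(b')$.

In unitary normalization the error has kernel at most $Cn^l(x+nx^3+e^{-cn})e^{-cnx^2}$, where $x=\operatorname{dist}(b,b')$. Schur's test gives $\|T-I\|=O(n^{-1/2})$. Case 1 now follows from Lemma~\ref{kernel}. In case 2 the monomials are eigenvectors of $T$, so $Q_j\|z^j\|^2=1+o(1)$. Also $\|z^j\|^2\le Cn\sup_{x>0}x^j/Q(x)$.
\end{proof}

\subsection{The Exponent and the Distance Distribution}

Put $u^*(\xi)=\inf_{x>0}[u(x)-\min(\xi,\theta)\ln x]$. This function is continuous for $\xi\ge0$, and it vanishes on $[y_-(0),y_+(0)]$.

\begin{Lemma}\label{apriori}
Let $u=u_{\theta,\rho}$ be reduced and $\tau=y_-(0)$. Then $R_{LP}(\theta,\tau)\le H(\theta)-\rho$. Codes with $w/n\to\theta$ and $t/n\to\tau$ satisfy, uniformly for $j\ge t$,
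\begin{equation}\label{aj}
a_j\le a_0\exp\big(-n\rho-nu^*(j/n)+o(n)\big).
\end{equation}
\end{Lemma}
\begin{proof}
Let $f_{\eta,\eta'}$ be the largest subharmonic function of growth $\theta\ln|z|+O(1)$ that is at most $u$ on
$$\{e^{i\omega}:\eta\le|\omega|\le\pi\}\cup[-1/\eta',-\eta].$$
We allow $\eta'=0$. This function equals $u$ on that set and is harmonic off it. The reflection argument of Lemma~\ref{shape} gives $f_{\eta,\eta'}(z)\le f_{\eta,\eta'}(|z|)$. It decreases to $f_{\eta,0}$ as $\eta'\to0$, and then to $u$ as $\eta\to0$. By Dini's theorem the convergence is uniform.

Fix $\epsilon>0$, put $r=e^{-\epsilon}$, and take first $\eta$ and then $\eta'>0$ small. By Lemma~\ref{cs}, $f_{\eta,0}^{r,\epsilon}$ is strict. Strictness survives small uniform perturbations that are harmonic in a fixed neighborhood of $[0,1]$. So $f=f_{\eta,\eta'}^{r,\epsilon}$ is strict. By convexity in $\ln x$, there is $\tau''<\tau$ with $xf'(x)<\tau''$ on $[0,1]$.

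Let $Q$ be a discretization of $f$, and put $P=\tau''nQ-zQ'$. Then $P$ also approximates $f$, by Cauchy's estimates. Lemma~\ref{pos} shows that $P$ is positive and that $P_j=(\tau''n-j)Q_j<0$ for $j\ge t$. The ratio $P(0)/P(1)$ has exponent $f(0)-f(1)$, which tends to $-\rho$ as the parameters tend to $0$. This proves the first claim.

By (\ref{del}), $a_j(j-\tau''n)Q_j\le a_0\tau''nQ_0$. The lower bound on $Q_j$ gives (\ref{aj}) in the same limit.
\end{proof}

\begin{Theorem}\label{lpthm}
For $0<\theta\le\frac12$ and $0<\tau<\bt$, we have $R_{LP}(\theta,\tau)=H(\theta)-\varrho(\theta,\tau)$.
\end{Theorem}
\begin{proof}
Lemmas~\ref{transfer}, \ref{reduce} and~\ref{apriori} give the upper bound. For the lower bound we follow the mass concentration idea of \cite{Sal1}. Let $P$ be feasible, with $\sum|P_j|=1$ and $P(0)/P(1)=e^{-n\rho_n}$. Suppose that $\rho_n\ge\rho+c$ along a subsequence, for some $\rho,c>0$. By Lemma~\ref{kernel}, $\min(\frac1n,\frac\theta w)\ln|P|\in\mathcal F(\theta,\rho)$ for large $n$.

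Since $P(1)>0$, we have $\sum_{j<t}|P_j|\ge\frac12$. So $\max_{|z|=r}|P|\ge r^t/(2t)$ for $r\le1$. With the angular monotonicity of $u_{\theta,\rho}$, whose proof did not use $u(1)=0$, this gives (\ref{slope}). Hence $\rho\le\varrho(\theta,\tau)$.
\end{proof}

\section{Cancellation in the Distance Distribution}\label{cancel}

This section proves a property of actual codes that goes beyond (\ref{del}). We pass from codewords to sums of many codewords, as in Vinogradov's method and Bourgain's two-source extractor \cite{Bou}.

\begin{Lemma}\label{bil}
There is an absolute constant $C$ with the following property. Let $B\ge1$ and $N\ge CB^4$ be integers, and let $|\frac\omega{2\pi}-\frac hN|\le N^{-2}$ with $\gcd(h,N)=1$. Let $X,Y\in\{0,1\}^m$ have the same law, let $\tilde X$ have i.i.d.\ Bernoulli$(\theta)$ entries, and let $Z$ be uniform on $\{0,\dots,B-1\}^m$, all four being independent. Assume $B\ge1/\theta$. If the density of $X+Z$ with respect to $\tilde X+Z$ has $L^2$ norm at most $e^{m/(8N^6)}$, then for large $m$,
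$$|\E e^{i\omega\langle X,Y\rangle}|\le e^{-m/(9N^{10})}.$$
\end{Lemma}
\begin{proof}
Let $M=N^2$, and let $S,T$ be independent sums of $M$ independent copies of $X$. Two applications of H\"older's inequality give
\begin{equation}\label{amp}
|\E e^{i\omega\langle X,Y\rangle}|^{M^2}\le\big|\E\,\phi_1(S)\phi_2(T)e^{i\omega\langle S,T\rangle}\big|
\end{equation}
for some functions with $|\phi_1|,|\phi_2|\le1$.

Put $\nu(s)=N^{-1}e^{-|s-\theta M|/N}$ on $\mathbb Z$, and extend $\nu$ to $\mathbb Z^m$ as a product. As $s$ runs through an interval of length $N/2$, the points $\omega s/2\pi$ are $1/(2N)$-separated modulo $1$. By the large sieve \cite{Mon}, every $N\times N$ block of consecutive rows and columns of $(e^{i\omega st})$ has norm $O(\sqrt N)$. Summing over blocks, the matrix $(\sqrt{\nu(s)\nu(t)}\,e^{i\omega st})$ has norm $O(N^{-1/2})$.

Let $\mathcal H=\{s:\Pr[S=s]>N^{m/4}\nu(s)\}$. The part of (\ref{amp}) with $S,T\notin\mathcal H$ is at most $(O(N^{-1/4}))^m\le2^{-m}$. It remains to bound $\Pr[S\in\mathcal H]$.

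Put $\gamma=N^{-3}$, and let $\mathcal A^+$ be the Hamming neighborhood of radius $\gamma m$ of a set $\mathcal A$. For a product measure, $\Pr[\mathcal A](1-\Pr[\mathcal A^+])\le e^{-\gamma^2m}$ \cite{McD}. So one of the two factors is at most $e^{-\gamma^2m/2}$. Using Cauchy--Schwarz in the first case, we get for every $\mathcal A$
$$\Pr[X+Z\in\mathcal A]\le\Pr[\tilde X+Z\in\mathcal A^+]+e^{-\gamma^2m/8}.$$
Apply this to the summands of $S+Z$ one at a time, conditioning on the others and reusing $Z$. This gives
$$\Pr[S\in\mathcal H]\le\Pr[\tilde S+Z\in\mathcal H']+Me^{-\gamma^2m/8}.$$
Here $\tilde S$ has independent binomial entries, and $\mathcal H'$ is the Hamming neighborhood of radius $m/N$ of $\mathcal H+[0,B)^m$ inside $[0,M+B)^m$.

We have $\nu(\mathcal H)\le N^{-m/4}$, and changing one coordinate changes $\nu$ by a factor of at most $e^{2N}$. So $\nu(\mathcal H')\le(O(BN^{-1/4}))^m$. Each coordinate of $\tilde S+Z$ has law at most $O(\theta^{-1/2})\nu$, by the local bound for binomial probabilities.

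To absorb the factor $\theta^{-1/2}\le B^{1/2}$, use the threshold $N^{3m/8}$ in place of $N^{m/4}$ in the definition of $\mathcal H$. The bound for $S,T\notin\mathcal H$ becomes $(O(N^{-1/8}))^m\le2^{-m}$, and $\Pr[\tilde S+Z\in\mathcal H']\le(O(B^{3/2}N^{-3/8}))^m\le2^{-m}$. Thus (\ref{amp}) is at most $3\cdot2^{-m}+2Me^{-\gamma^2m/8}$, which proves the lemma.
\end{proof}

From here to the end of Section~\ref{upper}, fix a reduced $u=u_{\theta,\rho}$ with $\tau=y_-(0)<\bt$, and put $\kappa=\min\{\tau,\bt-\tau\}$. A positive quantity is \emph{tame} if it lies between $\kappa^{A}$ and $\kappa^{-A}$ for an absolute constant $A$. The letters $c,C$ now denote tame quantities. The length $n$ tends to infinity after all other parameters are fixed. By Lemma~\ref{apriori} and (\ref{crude}), $L=H(\theta)-\rho$ is tame.

Suppose that a sequence of codes with parameters $(\theta,\tau)$ has rate at least $L-\Delta$, where $0<\Delta\le L/4$. By (\ref{aj}),
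\begin{equation}\label{tight}
a_0\le e^{(\rho+\Delta)n+o(n)},\qquad a_j\le e^{(\Delta-u^*(j/n))n+o(n)}\quad(j\ge t).
\end{equation}
In particular $a_j\le e^{\Delta n+o(n)}$ for $0<j\le\bt n$, since $y_+(0)\ge\bt$. For $r\le1$, the terms of $W(r)$ with $j>\bt n$ total at most $r^{\bt n}$. This is $e^{o(n)}$ times the term of $V(r)$ at $j=\lfloor\bt n\rfloor$. For $r\ge e^{-L}$, the term $j=0$ is at most $e^{-Ln/3}V(r)$. Hence
\begin{equation}\label{WV}
W(r)\le e^{2\Delta n}V(r)\qquad(e^{-L}\le r\le1).
\end{equation}

\begin{Lemma}\label{osc}
Let $c_0$ be a sufficiently small tame number and $N$ a sufficiently large tame prime. There is a tame $c$ such that, if $\Delta\le c$, then
$$|W(re^{i\omega})|\le e^{-cn}V(r)$$
whenever $1-c_0\le r\le1-c_0/4$ and $|\frac\omega{2\pi}-\frac hN|\le N^{-2}$ with $N\nmid h$.
\end{Lemma}
\begin{proof}
Reveal each coordinate of a random codeword independently with probability $\lambda$. Let $\ell_\lambda$ be the density of this observation with respect to the same observation of an i.i.d.\ Bernoulli$(\theta)$ word. Write $\tilde\E$ for expectation under the latter law. With $\pi(1)=\theta$ and $\pi(0)=1-\theta$,
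$$\tilde\E\ell_\lambda^2=\E\prod_i\Big(1-\lambda+\lambda\frac{1[X_i=Y_i]}{\pi(X_i)}\Big)=e_\lambda W(r_\lambda),\qquad r_\lambda=\frac{(1-\lambda)^2}{(1-\lambda+\frac\lambda\theta)(1-\lambda+\frac\lambda{1-\theta})},$$
where $e_\lambda$ does not depend on the code. Taking all of $J(n,w)$ as the code shows that $1\le e_\lambda V(r_\lambda)\le e^{o(n)}$.

Define the tame number $\lambda_*<\frac13$ by $r_{\lambda_*}=e^{-L}$. By (\ref{WV}), $\tilde\E\ell_\lambda^2\le e^{3\Delta n}$ for $\lambda\le\lambda_*$. For small $c_0$, the given $r$ equals $r_\lambda$ for a tame $\lambda\le\lambda_*/2$. Write $\ell=\ell_\lambda$. The same computation with the phase included gives
$$|W(re^{i\omega})|/V(r)\le\tilde\E[\ell^2|\phi|].$$
Here $\phi=\E e^{i\omega\langle X',Y'\rangle}$, and $X',Y'$ are independent samples of the hidden coordinates given the observation.

Let $B=\lceil2/\lambda_*+1/\theta\rceil$ and $\eta=N^{-6}/16$. Observing $X_i+Z_i$ at a hidden coordinate reveals $X_i$ with probability $1/B$, and otherwise says nothing about it. So the density $\ell'$ of this enlarged observation also satisfies $\tilde\E\ell'^2\le e^{3\Delta n}$.

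Let $\mathcal B$ be the event that fewer than $n/2$ coordinates are hidden, or that the conditional mean of $\ell'^2$ given the first observation exceeds $e^{\eta n}$. For $\Delta\le\eta/6$, it has reference probability at most $e^{-c'n}$ with $c'$ tame. Outside $\mathcal B$, either $\ell^2\le e^{-\eta n}$, or Lemma~\ref{bil} applies to $X'$. Therefore
$$\tilde\E[\ell^2|\phi|]\le\tilde\E[\ell^21_{\mathcal B}]+e^{-\eta n}+e^{3\Delta n-n/(18N^{10})}.$$

Finally, $\ell$ is a multilinear polynomial in the independent centered variables $1[i\text{ revealed}](x_i-\theta)$, with coefficients that do not depend on $\lambda$. Their variance is proportional to $\lambda$. So, for any $\gamma>0$, the part of $\ell$ of degree above $\gamma n$ has squared norm at most $2^{-\gamma n}e^{3\Delta n}$. For the remaining part $f$, Bonami's lemma \cite[Ch.~9]{OD} gives $\|f\|_4^2\le C^{\gamma n}\|f\|_2^2$. Hence
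$$\tilde\E[\ell^21_{\mathcal B}]\le2e^{3\Delta n}\big(2^{-\gamma n}+C^{\gamma n}e^{-c'n/2}\big).$$
A small tame $\gamma$ completes the proof.
\end{proof}

\section{An Upper Bound Below the Linear Program}\label{upper}

\begin{Theorem}\label{cw}
There is an absolute constant $\Lambda$ such that, for all $0<\theta\le\frac12$ and $0<\tau<\theta(1-\theta)$,
$$R(\theta,\tau)\le R_{LP}(\theta,\tau)-\min\{\tau,\ \theta(1-\theta)-\tau\}^{\Lambda}.$$
\end{Theorem}
\begin{proof}
By Lemmas~\ref{transfer} and~\ref{reduce} and Theorem~\ref{lpthm}, it suffices to refute (\ref{tight}) for a reduced $u$ and a small tame $\Delta$. We push a short piece of the arc outward. This improves $u$ near $1$, but creates coefficients of the wrong sign. These oscillate at a frequency to which Lemma~\ref{osc} applies.

\emph{Step 1: a frequency and a window.}
Let $\xi(r)\in(0,\theta)$ solve $(\theta-\xi)(1-\theta-\xi)r=\xi^2$, so that $\xi(1)=\bt$. By Stirling's formula, the $j$th term of $V(r)$ is at most $V(r)e^{-n(j/n-\xi(r))^2+o(n)}$. Put $\xi_0=(\tau+\bt)/2$, and take $c_0$ so small that $\xi(1-c_0)\ge(\xi_0+\bt)/2$.

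By (\ref{red}), $y_-$ takes the value $\xi(1-c_0/2)$ at a tame distance from $\alpha$. Up to that point it has a tame Lipschitz constant, by reflection and $|y|\le C$. So this point is also at a tame distance from $0$. Choose a large tame prime $N$ and a nearby $\omega_0=2\pi h/N$ such that
$$\xi_1:=y_-(\omega_0)=\xi(r_1),\qquad|r_1-1+c_0/2|\le c_0/8.$$
By the estimates that gave (\ref{WV}), Lemma~\ref{osc} remains true if $W$ is restricted to $\xi_0<j/n\le\bt$. Put $\varphi(j)=0$ outside this range. Inside it, put
$$\varphi(j)=(w+1)(n-w+1)\,v_j\iint x_1^j(1-x_1)^{w-j}x_2^j(1-x_2)^{n-w-j}\,dx_1dx_2.$$
The integral is over a small tame square centered at $(\frac{\xi_1}\theta,\frac{\xi_1}{1-\theta})$. Over $[0,1]^2$ the same expression equals $1$, so $0\le\varphi\le1$. For some tame $\beta$,
\begin{equation}\label{win}
1-\varphi(j)\le e^{-\beta n}\ \text{ if }|j/n-\xi_1|\le3\beta,\qquad\Big|\sum_ja_j\varphi(j)e^{-(s+i\omega)j}\Big|\le e^{-\beta n}\ \text{ if }0\le s\le\beta,\ |\omega-\omega_0|\le\beta.
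\end{equation}
The first bound is the concentration of beta distributions. For the second, apply Lemma~\ref{osc} inside the integral, with $r=e^{-s}x_1x_2/((1-x_1)(1-x_2))$. Then use $\binom nw(1-x_1)^w(1-x_2)^{n-w}V(r)\le1$.

\emph{Step 2: deforming $u$.}
Take a tame $\delta\le\beta$, and consider the box $|\ln|z||\le3\delta$, $|\arg z-\omega_0|\le3\delta$. For small $\delta$, the inner and outer parts of $u$ continue to harmonic functions $u_-,u_+$ on this box. They satisfy
$$|\partial u_-/\partial\ln|z|-\xi_1|\le\beta,\qquad\partial(u_+-u_-)/\partial\ln|z|\ge c.$$
Everything done in the box is repeated in its complex conjugate. The tame number $\epsilon$ will be chosen last, and $c,C$ do not depend on it.

Enlarge the unit disc by adding the region
$$0\le\ln|z|<\epsilon\big(1-(\arg z-\omega_0)^2/\delta^2\big)$$
and its conjugate. Then remove $[-1,-\eta]$. Let $\tilde u$ be the Poisson modification of $u$ in this domain. It is subharmonic, satisfies $\tilde u\ge u$, and meets the hypotheses of Lemma~\ref{cs}. Take $\eta$ so small that $\tilde u-u\le\epsilon^3$ on $[-\eta,0]$.

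Let $\psi=\tilde u-u$ in the disc and $\psi=\tilde u-u_-$ in the added regions. It is harmonic off the negative axis. It equals $u_+-u_-$ on the two new boundary arcs and vanishes on the rest of the boundary. So $0\le\psi\le C\epsilon$, and $\psi\ge c\epsilon$ on the middle halves of the new arcs. Harnack's inequality gives $\psi(\frac12)\ge c\epsilon$. Applied again in the disc $|z-\frac12|<\frac12$, it gives a tame $c_1$ with
\begin{equation}\label{gain}
\tilde u(e^{-s})\ge-\tau s+c_1\epsilon s\qquad(0\le s\le1).
\end{equation}
Now fix
$$\sigma=c_1\epsilon/4,\qquad s=\sigma L,\qquad\gamma=c_1L(\xi_0-\tau)/8.$$
By Beurling's estimate, $\psi\le C\epsilon x^{1/2}$ at distance $x$ from an end of a new arc. So there is $\delta'<\delta$, with $\delta-\delta'$ tame and independent of $\epsilon$, such that
\begin{equation}\label{ends}
\tilde u(e^{i\omega})\le\gamma\epsilon\qquad(0\le\omega\le\pi,\ |\omega-\omega_0|\ge\delta').
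\end{equation}

Consider the smaller box $|\ln|z||<\delta$, $|\arg z-\omega_0|<(\delta+\delta')/2$. Schwarz reflection of $\tilde u-u_+$ in the new arc continues the inner part of $\tilde u$ to a harmonic function $\tilde u_-$ on it. This reflection is within $C\epsilon$ of reflection in the circle. So $\tilde u_--u_-$ and its gradient are at most $C\epsilon$ there, and $\tilde u=\max(\tilde u_-,u_+)$.

\emph{Step 3: the test polynomial.}
Write $n=n_1+n_2$, with $n_1\sim\sigma n$ even. Let $V_1$ be the polynomial $V$ of $J(n_1,\lfloor\theta n_1\rfloor)$. It is positive, and so is $V_1(e^{-s}z)$, since $e^{s\langle\x,\y\rangle}$ is a positive semidefinite kernel. As $\rho<H(\theta)$, Lemma~\ref{kernel} gives $\frac1{n_1}\ln|V_1|\in\mathcal F(\theta,\rho)$. Hence $|V_1|\le e^{n_1u}$.

For the remaining length and weight, let $Q$ be a discretization of
$$f=(1-\epsilon^3)\tilde u+\epsilon^3\theta\ln|1+\tau z|.$$
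In the smaller box, $f=\max(\re G_-,\re G_+)$ with $G_\pm$ holomorphic. There we take the zeros of $Q$ to be exactly those of $e^{n_2G_-}+e^{n_2G_+}$. They lie on the new arc and have the correct limiting distribution. In that box,
$$Q=\Theta\cdot(e^{n_2G_-}+e^{n_2G_+}),$$
with $\Theta$ holomorphic and free of zeros. The harmonic functions $\frac1n\ln|\Theta|$ tend to $0$ in $L^1_{\rm loc}$, and hence locally uniformly.

Put $P=QV_1$. Then $\frac1n\ln|P|\le\tilde u+C\epsilon^3$ on compact sets. Inside the smaller box, $P=P^-+P^+$ with holomorphic terms that satisfy
$$\tfrac1n\ln|P^-|\le(1-\sigma)\tilde u_-+\sigma u+C\epsilon^3,\qquad\tfrac1n\ln|P^+|\le(1-\sigma)u_++\sigma u+C\epsilon^3.$$
By Lemmas~\ref{kernel}, \ref{cs} and~\ref{pos}, $P(e^{-s}z)$ is positive. So (\ref{del}), (\ref{gain}) and $V_1(e^{-s})\ge e^{-sn_1}$ give
\begin{equation}\label{lower}
\sum_ja_jP_je^{-sj}\ge P(e^{-s})\ge\exp n\big(-\tau s+\tfrac14c_1\epsilon s-C\epsilon^3\big).
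\end{equation}

\emph{Step 4: the opposite estimate.}
We show that the left side of (\ref{lower}) is at most $\exp n(-\tau s+\Delta+C\epsilon^3)$. Write $\xi=j/n$. There are four ranges.

(a) For $j=0$, the exponent is at most $\rho+\Delta-(1-\sigma)\rho-\sigma H(\theta)+C\epsilon^3=-s+\Delta+C\epsilon^3$.

(b) Let $t\le j\le\xi_0n$. In Cauchy's formula for $P_j$, replace the arc $|\omega-\omega_0|\le2\delta$ of the unit circle by three sides of a rectangle of depth $\delta$ inside the disc, in the variable $\ln z$. On these sides, $\psi\le C\epsilon|\ln|z||$ and $u\le(\xi_1-\beta)\ln|z|$. Since $\xi\le\xi_1-3\beta$, we get $\tilde u\le\xi\ln|z|$ on the whole contour. So $|P_j|\le e^{C\epsilon^3n}$, and (\ref{tight}) gives the claimed bound.

(c) Let $\xi_0<\xi\le y_+(0)$, and put
$$E_j=\frac1\pi\re\int_{\omega_0-\delta'}^{\omega_0+\delta'}P^-(e^{i\omega})e^{-ij\omega}\,d\omega.$$
By (\ref{ends}) and the bound on $P^+$, we have $|P_j-E_j|\le e^{(\gamma\epsilon+C\epsilon^3)n}$.

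The derivative of $(1-\sigma)\tilde u_-+\sigma u$ in $\ln|z|$ is within $2\beta$ of $\xi_1$. If $|\xi-\xi_1|\ge3\beta$, replace the path in $E_j$ by three sides of a rectangle of depth $\delta/2$, inward if $\xi<\xi_1$ and outward otherwise. The bound on the integrand decreases along the radial sides and is exponentially small on the far side. So (\ref{ends}) gives $|E_j|\le e^{(\gamma\epsilon+C\epsilon^3)n}$. If $|\xi-\xi_1|\le3\beta$, then $(1-\varphi(j))|E_j|\le e^{(C\epsilon-\beta)n}$.

In both cases,
$$|P_j-\varphi(j)E_j|\le e^{2\gamma\epsilon n}=e^{(\xi_0-\tau)sn}.$$
So these differences obey the claimed bound. By (\ref{win}), what remains is
$$\Big|\sum_ja_j\varphi(j)E_je^{-sj}\Big|\le e^{(C\epsilon-\beta)n}\le e^{-\tau sn}.$$

(d) Let $\xi>y_+(0)$. Use circles of radius $x\ge e^\epsilon$, on which $\tilde u=u\le u(x)$. The infimum that defines $u^*(\xi)$ may be taken over $x\ge1$, and $u(e^\epsilon)\le y_+(0)\epsilon+C\epsilon^2$. So restricting it to $x\ge e^\epsilon$ costs at most $C\epsilon^2$. Thus $|P_j|\le\exp n(u^*(\xi)+C\epsilon^2)$. By (\ref{tight}), the term is at most $\exp n(\Delta+C\epsilon^2-\xi_0s)$. This suffices because $s$ is a tame multiple of $\epsilon$.

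Comparing with (\ref{lower}), we obtain $c_1^2L\epsilon^2/16\le\Delta+C\epsilon^3$. This is false for a small tame $\epsilon$ and $\Delta\le\epsilon^3$.
\end{proof}

\section{Asymptotic Performance of Nonuniform Codes}\label{perf}

\subsection{Z-Channels}

By Theorem~\ref{lpthm}, the best bound that the program gives is
$$U(p)=\sup\big\{H(\theta)-\varrho(\theta,p\theta):\ 0<\theta\le\tfrac12,\ \theta<1-p\big\}.$$
It is at most the right side of (\ref{old}), because the program contains the sphere-packing bound.

\begin{Theorem}\label{main}
There is an absolute constant $\Lambda$ such that, for all $0<p,q_e<1$,
$$\limsup_{n\to\infty}\frac1n\ln B_\beta(n,p,q_e)\le U(p)-\big(p(1-p)\big)^\Lambda.$$
For $p\le\frac12-\frac1\pi$,
\begin{equation}\label{explicit}
U(p)=\max_{k:\ \tau_k\le p/2}\big[H(\tau_k/p)-\rho_k\big].
\end{equation}
\end{Theorem}
\begin{proof}
Let $\x\ne\y$ be codewords of weight $w$. If $d(\x,\y)\le t_\downarrow(w)$, both can be received as their coordinatewise product. So $d(\x,\y)>t_\downarrow(w)$.

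Take the most frequent weight $w$ in an optimal code. Pass to a subsequence that attains $\eta_\beta$ and has $w/n\to\theta$. Since $\eta_\beta>0$, we have $0<\theta<1$, and the law of large numbers gives $t_\downarrow(w)/n\to p\theta$. Thus $\eta_\beta\le R(\theta,p\theta)$. If $\theta>\frac12$, complementation gives $R(\theta,p\theta)\le R(1-\theta,p(1-\theta))$. So we may assume $\theta\le\frac12$.

The lower bound in (\ref{crude}), at weight $(1-p)/2$, gives $U(p)\ge(1-p)^4/8$. If $\bt-p\theta\le c(1-p)^9$ for a small absolute $c$, the upper bound in (\ref{crude}) gives $\eta_\beta\le U(p)/2$. Otherwise both $\bt-p\theta$ and $p\theta$ are at least $cp(1-p)^9$, and Theorem~\ref{cw} applies. Enlarging $\Lambda$ covers both cases.

If $p\le\frac12-\frac1\pi$, every $0<\theta\le\frac12$ has $p\theta=\tau_k$ for some $k\le1$. By (\ref{ell}), $\theta\ge4\tau_k\ge\theta_k$. Lemma~\ref{flat} then gives (\ref{explicit}).
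\end{proof}

\subsection{Extension to Binary Asymmetric Channels}

Suppose that errors $0\to1$ also occur, with probability $p_\uparrow\le p_\downarrow$. A codeword of weight $w$ must then correct $t_\downarrow(w)=p_\downarrow w+o(n)$ errors of one type together with $t_\uparrow(w)=p_\uparrow(n-w)+o(n)$ of the other \cite{ZJB}. Put $\tau(\theta)=p_\downarrow\theta+p_\uparrow(1-\theta)$.

\begin{Theorem}
Let $p_\downarrow>0$ and $\sqrt{p_\downarrow}+\sqrt{p_\uparrow}<1$. The upper limit of the rates of these codes is strictly less than
$$\sup\big\{R_{LP}(\theta,\tau(\theta)):\ 0<\theta\le\tfrac12,\ \tau(\theta)<\theta(1-\theta)\big\}.$$
\end{Theorem}
\begin{proof}
Let two words of equal weight be at distance $d\le t_\downarrow+t_\uparrow$. Both can be received as the word formed by their common ones together with $\min(d,t_\uparrow)$ private ones of each. So, as in the previous proof, the rate is $0$ or at most $R(\theta,\tau(\theta))$ for some $\theta\le\frac12$. The hypothesis makes the set in the supremum nonempty, so the supremum is positive. If $\theta$ lies in that set, Theorem~\ref{cw} applies. Otherwise the rate is $0$.
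\end{proof}

\section{Concluding Remarks}\label{concl}

For every crossover probability, the rate of nonuniform codes lies below the best linear programming bound, by at least a fixed power of $p(1-p)$. The exact rate remains unknown. In particular, we have not decided whether the lower bound in (\ref{old}) is tight. As $p\to1$, that bound has order $(1-p)^2$, while \cite{MRRW} gives $O((1-p)^2\ln\frac1{1-p})$. The saving in Lemma~\ref{bil} is too small to remove the logarithm.

\end{document}
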